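# Accelerated Mixed Packing and Covering LP Solvers

Claude

*Autonomous unpublished manuscript*

(Achieving $\widetilde O(1/\varepsilon)$ Depth and $\widetilde O(N+\sqrt{N(n+m)}/\varepsilon)$ Time)

**Abstract**

Allen-Zhu and Orecchia showed that a packing linear program (LP) with $n$ variables, $m$ constraints and $N$ nonzero entries can be solved to multiplicative error $\varepsilon$ in time $\widetilde O(N/\varepsilon)$. The same bound was later obtained for covering LPs, and Diakonikolas and Kornowski recently obtained it in parallel. None of these results allows packing and covering constraints in the same program.

We give a width-independent solver for *mixed* packing and covering LPs. Its deterministic version uses $O(\varepsilon^{-1}\log^3(nm/\varepsilon))$ matrix-vector products, which is optimal up to logarithmic factors. Its randomized version runs in time $\widetilde O(N+\sqrt{N(n+m)}/\varepsilon)$. Already for pure packing and pure covering, this improves both $\widetilde O(N/\varepsilon)$ and the $\widetilde O(N+(n+m)/\varepsilon^2)$ bound of Koufogiannakis and Young.

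The solver is a primal-dual method with diagonal step sizes. The step sizes are set by row weights that only increase, and each weight changes only logarithmically many times.

# 1 Introduction

A mixed packing and covering LP is given by nonnegative matrices $P$ and $C$ with $n$ columns, $m$ rows in total, and $N$ nonzero entries in total. In standard form, the task is to

$$\text{find } x\ge 0 \text{ such that } Px\le \mathbb 1 \text{ and } Cx\ge \mathbb 1. \tag{1.1}$$

We assume that no row or column is zero in the whole system, so $\max\{n,m\}\le N\le nm$. A vector $x\ge0$ is an *$\varepsilon$-approximate solution* if $Px\le(1+\varepsilon)\mathbb 1$ and $Cx\ge\mathbb 1$. A solver must return such a vector or correctly report that (1.1) is infeasible.

The pure packing LP $\max\{\mathbb 1^Tx: Px\le \mathbb 1,\ x\ge0\}$ and its dual covering LP reduce to (1.1) by turning the objective into a constraint. We are interested in *width-independent* solvers, whose cost does not depend on the magnitudes of the entries. The notation $\widetilde O$ hides powers of $\log(nm/\varepsilon)$. Table 1 lists the closest earlier results.

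**Pure Packing and Covering Solvers.** The first width-independent nearly linear-time solver is due to Luby and Nisan [10]. Koufogiannakis and Young [9] reached time $\widetilde O(N+(n+m)/\varepsilon^2)$. Allen-Zhu and Orecchia [2] obtained $\widetilde O(N/\varepsilon)$ for packing and $\widetilde O(N/\varepsilon^{1.5})$ for covering, and Wang, Rao and Mahoney [15] improved the latter to $\widetilde O(N/\varepsilon)$. These three algorithms are randomized and sequential. In November 2026, Diakonikolas and Kornowski [8] gave a deterministic solver with $\widetilde O(N/\varepsilon)$ work and $\widetilde O(1/\varepsilon)$ depth, together with a nearly matching lower bound on matrix-vector products.

**Mixed Solvers.** Young [16, 17] solved (1.1) in time $\widetilde O(N/\varepsilon^2)$, and Chekuri and Quanrud [5] in time $\widetilde O(N/\varepsilon+m/\varepsilon^2+n/\varepsilon^3)$. Mahoney, Rao, Wang and Zhang [11] obtained depth $\widetilde O(1/\varepsilon^3)$. According to the survey in [8], no width-independent mixed solver was known with depth better than $1/\varepsilon^2$. Boob, Sawlani and Wang [3] reached a $1/\varepsilon$ rate, but they pay a factor $\Delta$, the largest number of nonzero entries in a row.

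| Paper | Problem | Total work | Depth |
|---|---|---|---|
| Koufogiannakis and Young [9] | pure | $N+(n+m)/\varepsilon^2$ | sequential |
| Allen-Zhu and Orecchia [2], Wang et al. [15] | pure | $N/\varepsilon$ | sequential |
| Diakonikolas and Kornowski [8] | pure | $N/\varepsilon$ | $1/\varepsilon$ |
| Young [17] | mixed | $N/\varepsilon^2$ | $1/\varepsilon^4$ |
| Mahoney et al. [11] | mixed | $N/\varepsilon^3$ | $1/\varepsilon^3$ |
| Chekuri and Quanrud [5] | mixed | $N/\varepsilon+m/\varepsilon^2+n/\varepsilon^3$ | sequential |
| Boob et al. [3] | mixed | $\Delta N/\varepsilon$ | $\Delta/\varepsilon$ |
| **Theorem 1.1** (deterministic) | mixed | $N/\varepsilon$ | $1/\varepsilon$ |
| **Theorem 1.2** (randomized) | mixed | $N+\sqrt{N(n+m)}/\varepsilon$ | $1/\varepsilon$ |

Table 1: Approximate solvers, with logarithmic factors omitted.

## 1.1 Our Results

Let $\varepsilon\in(0,1/5]$.

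**Theorem 1.1.** *There is a deterministic solver for (1.1) that accesses the input through $O(\varepsilon^{-1}\log^3(nm/\varepsilon))$ products of $P$, $C$ and their transposes with vectors. It has work $O(N\varepsilon^{-1}\log^3(nm/\varepsilon))$ and depth $\widetilde O(1/\varepsilon)$.*

**Theorem 1.2.** *There is a randomized algorithm for (1.1) with expected work*

$$\widetilde O\Big(N+\frac{\sqrt{N(n+m)}}{\varepsilon}\Big)$$

*and depth $\widetilde O(1/\varepsilon)$. It returns either an $\varepsilon$-approximate solution or "infeasible". If (1.1) is feasible, it returns "infeasible" with probability at most $\varepsilon/(nm)$.*

**Corollary 1.3.** *With probability at least $2/3$, a pure packing LP and its dual covering LP can be solved to within a factor $1+\varepsilon$ in expected time $\widetilde O(N+\sqrt{N(n+m)}/\varepsilon)$.*

*Proof.* Let $\rho$ be the smallest column sum of $P$. The common optimum lies in $[1/\rho,m/\rho]$. For either LP, add the constraint that the objective is at least as good as a guess, and binary search over guesses that are powers of $1+\Theta(\varepsilon)$. This takes $O(\log(\varepsilon^{-1}\log 2m))$ calls to Theorem 1.2. Errors are one-sided, so repeating each call makes the total error probability small. □

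**Comparison.** The term $\sqrt{N(n+m)}/\varepsilon$ is the geometric mean of $N$ and $(n+m)/\varepsilon^2$, and it is also $O(N/\varepsilon)$. Hence, up to logarithms, Theorem 1.2 is never worse than any row of Table 1. For $m=n$, $N=n^{1.5}$ and $\varepsilon=n^{-0.5}$, the earlier pure bounds are all $n^2$, while ours is $n^{1.75}$. Carmon, Jin, Sidford and Tian [4] obtained a bound of this shape for matrix games with additive error. For multiplicative error, their bound depends on the width.

**Optimality.** Diakonikolas and Kornowski [8] prove that every deterministic algorithm needs $\Omega(\varepsilon^{-1}\log(1/\varepsilon))$ matrix-vector products on some covering LPs of size $\mathrm{poly}(1/\varepsilon)$. By the binary search above, (1.1) needs $\Omega(1/\varepsilon)$ products. So Theorem 1.1 is optimal up to logarithmic factors. We do not settle those factors, and for pure LPs the bounds of [2, 8] have one logarithm fewer than Theorem 1.1. We also do not know whether the running time in Theorem 1.2 is optimal.

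## 1.2 Main Challenge and Our Approach

**A Geometry That Keeps Moving.** Let $A$ be the matrix formed by stacking $P$ and $C$, and let $y$ be the vector of Lagrange multipliers. The natural step size for $x_i$ is inversely proportional to $(A^Ty)_i$, which changes in every iteration. Sherman's area convexity [14] handles such a dependence with a regularizer that couples $x$ and $y$, and both [3] and [8] use coupled regularizers. A moving geometry also obstructs sampling, because the sampling probabilities move with it.

**Our High-Level Approach.** We write the multiplier of row $j$ as a *weight* $\omega_j$ times a *queue* $q_j$. The queue accumulates the violation of row $j$, divided by a polylogarithmic parameter $L$. The primal step sizes depend only on the weights. When a queue reaches $1$, we empty it and double its weight. When $(A^T\omega)_i$ passes a power of two, we restart $x_i$.

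Emptying a queue releases potential of order $L\omega_j$, and for large enough $L$ this pays for the restarts. As a result, the weights stay polynomially bounded. Each row therefore doubles $O(\log(nm/\varepsilon))$ times, and its total violation over the entire run is polylogarithmic. Averaging $\widetilde O(1/\varepsilon)$ iterates gives the solution.

Covering rows need two more arguments, because they may be heavily over-satisfied. A row that is over-satisfied by the current iterate sleeps for that iteration. A row that is over-satisfied by the true solution makes restarts more expensive, but its slack in the Lagrangian pays the difference.

Since the weights rarely change, we can also replace the exact products by variance-reduced samples. Occasional exact products feed the accumulated sampling error back into the queues.

**Ideas from Earlier Work.** The basic step is the predictor-corrector form [6] of the extragradient and mirror prox methods [12], with diagonal step sizes as in [13]. Weighting the primal geometry by dual quantities comes from [14]. Increasing weights also drive width reduction in [7]. Sampling the difference from a snapshot is from [4], and randomly timed snapshots are used in [1]. Sampling a sorted column with a single threshold, and discarding covering rows once they are satisfied, appear in [5, 9, 16]. Our contribution is the doubling and restart scheme, its amortized analysis, and its combination with sampling.

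**Arithmetic Precision.** As in [2], we count exact operations on real numbers.

**Roadmap.** Section 2 normalizes the LP. Section 3 analyzes the solver and proves Theorem 1.1. Section 4 constructs the sampled estimates and proves Theorem 1.2, using the implementation in Appendix A.

# 2 Normalization of the Mixed Linear Program

**Notations.** We index columns by $i$ and rows by $j$. Let $\sigma_j=+1$ for a packing row and $\sigma_j=-1$ for a covering row. The violation of row $j$ is

$$g_j(x)=\sigma_j\big((Ax)_j-1\big).$$

We write $(a)_+=\max\{a,0\}$, and we set $U=2nm/\varepsilon\ge10$.

**Proposition 2.1.** *With $O(1)$ matrix-vector products, we can rescale the instance and delete some rows and columns so that the following hold.*

*(a) $A\mathbb 1\le\mathbb 1$, and no column of $A$ is zero.*

*(b) If the original instance is feasible, there is a vector $u$ with $\mathbb 1\le u\le U\mathbb 1$ and $g(u)\le0$.*

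*(c) Every $x\ge\mathbb 1$ with $g(x)\le\varepsilon\mathbb 1$ yields a $4\varepsilon$-approximate solution of the original instance.*

*Proof.* A variable that appears in no packing row can be made large enough to satisfy all of its covering rows. Delete these variables and rows. Scale the remaining columns so that each column of $P$ sums to $\varepsilon/n$, and then divide $P$ by $1+\varepsilon$. Finally, delete the covering rows with $(C\mathbb 1)_j\ge1$, which hold for every $x\ge\mathbb 1$. This gives (a).

If $x^*$ is feasible after the column scaling, then $u=x^*+\mathbb 1$ satisfies $g(u)\le0$. Summing its packing constraints gives $\frac{\varepsilon}{n(1+\varepsilon)}\mathbb 1^Tu\le m$, which proves (b).

For (c), the vector $x/(1-\varepsilon)$ satisfies all covering rows. Its original packing values are at most $(1+\varepsilon)^2/(1-\varepsilon)\le1+4\varepsilon$. □

From now on the instance is normalized, and $n,m,N$ keep their original values. The factor $4$ in (c) is removed by starting from $\varepsilon/4$.

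**Two Scalar Steps.** For $a,b>0$ define

$$D(a,b)=a\ln(a/b)-a+b,\qquad h(a,b)=(\sqrt a-\sqrt b)^2.$$

**Fact 2.2.** *For $a,b,c>0$:*

*(a) $D(a,b)\ge h(a,b)$, and $D(a,1)\le a\ln a$ if $a\ge1$.*

*(b) $D(c,a)+D(c,b)-2D(c,\sqrt{ab})=h(a,b)$.*

*(c) $(a-b)^2\le2(a+b)h(a,b)$, and $h(a,c)\le2h(a,b)+2h(b,c)$.*

The first inequality follows from $\ln(a/b)\ge2(1-\sqrt{b/a})$. The others follow by expansion.

**Lemma 2.3** (primal step)**.** *Let $u,x\ge1$, $\kappa>0$, $d\in\mathbb R$, and $x^+=\max\{1,x\exp(-d/\kappa)\}$. Then*

$$\kappa\big(D(u,x^+)-D(u,x)\big)\le d(u-x^+)-\kappa h(x^+,x).$$

*Proof.* We have $D(u,x)-D(u,x^+)-D(x^+,x)=(u-x^+)\ln(x^+/x)$. Either $\kappa\ln(x^+/x)=-d$, or else $\kappa\ln(x^+/x)\ge-d$ and $x^+=1\le u$. In both cases $\kappa(u-x^+)\ln(x^+/x)\ge-d(u-x^+)$. Now apply Fact 2.2(a). □

**Lemma 2.4** (dual step)**.** *Let $q\ge0$, $a,b\in\mathbb R$, $\hat q=(q+a)_+$ and $q^+=(q+b)_+$. Then*

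$$(q^+)^2\le q^2+2b\hat q+(b-a)^2-(\hat q-q)^2.$$

*Proof.* Since $q+b\le\hat q+b-a$, we have $(q^+)^2\le(\hat q+b-a)^2$. Expand the square and use $a\hat q=(\hat q-q)\hat q$. □

# 3 Our Mixed LP Solver

We fix the following parameters, without trying to optimize constants:

$$\ell=\lceil\log_2U\rceil\ge4,\quad R=3\ell,\quad K=24R,\quad L=288K\ell,\quad T=\lceil8LR/\varepsilon\rceil.$$

Thus $K\ge288$ and $T=O(\ell^3/\varepsilon)$. The solver stores the following quantities.

- Row $j$ has a weight $\omega_j$, a queue $q_j$, a snapshot $q_j^\circ$ and a residual $r_j$.
- Column $i$ has a value $x_i$, a snapshot $x_i^\circ$ and a weight $w_i$. The weight $w_i$ is $(A^T\omega)_i$ rounded up to an integer power of two.

To *reset* row $j$ means to set $q_j=q_j^\circ=r_j=0$. A row is *clean* if it has not been reset since the last refresh in Line 5, or since the start if there has been no refresh.

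---

**Algorithm 1** $\texttt{MixedLPSolver}(A,\varepsilon,p)$

Initialize $x=x^\circ=\mathbb 1$, $q=q^\circ=r=0$ and $\omega=\mathbb 1$. For $t=1,\dots,T$ do:

1. **Sleep.** Obtain an estimate $s_j$ of $(Ax)_j$ for each row that is not retired. A covering row is *asleep* in this iteration if it is retired or $s_j>4L$. All other rows are *awake*. Reset the rows that are asleep. *Retire* a row once its estimates $s_j$, summed over the iterations in which it slept, reach $2T$.

2. **Predict.** Set $\hat q_j=(q_j+\sigma_j(s_j-1)/L)_+$ for awake rows and $\hat q_j=0$ for the others. Set $y_j=\omega_j\hat q_j$.

3. **Primal step.** Obtain an estimate $\widetilde\nabla_i$ of $\nabla_i=\sum_jA_{ji}\sigma_jy_j$. Set
$$x_i^+=\max\{1,\ x_i\exp(-\widetilde\nabla_i/(Kw_i))\},$$
and record $x^{(t)}=x^+$.

4. **Correct.** For each awake row, obtain an estimate $s_j^+$ of $(Ax^+)_j$ and set $q_j\leftarrow(q_j+\sigma_j(s_j^+-1)/L)_+$. If the row is also clean, add $\sigma_j((Ax^+)_j-s_j^+)/L$ to $r_j$. Set $x\leftarrow x^+$.

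5. **Refresh.** With probability $p$, do all of the following: replace every $x_i$ and $x_i^\circ$ by $\sqrt{x_ix_i^\circ}$; replace every $q_j$ and $q_j^\circ$ by $\frac12(q_j+q_j^\circ+r_j)_+$; set $r\leftarrow0$.

6. **Double.** For each row with $q_j\ge1$, double $\omega_j$ and reset the row. Recompute $w$, and *restart* each column whose weight changed by setting $x_i=x_i^\circ=1$. If some $\omega_j=2^R$, stop and return "infeasible".

Let $\bar x=\frac1T\sum_tx^{(t)}$. Return $\bar x$ if $g(\bar x)\le\varepsilon\mathbb 1$, and "infeasible" otherwise.

---

We always have $x,x^\circ\ge\mathbb 1$. At the start of each iteration, $q_j,q_j^\circ\in[0,1)$.

**Remark 3.1.** The deterministic solver uses exact products and $p=0$. Then $x^\circ=\mathbb 1$ and $q^\circ=r=0$ throughout, and these variables can be ignored. In the sampled solver, $r$ is read only in Line 5, and it is computed only there.

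## 3.1 Convergence Statement

**Definition 3.2.** The estimates have *batch size* $B\in[1,\infty]$ if, conditioned on everything that precedes them, they are unbiased and satisfy the following.

**(E1)** If $(Av)_j\le5L$, the estimate of $(Av)_j$ has variance at most $\frac2B\sum_iA_{ji}h(v_i,x_i^\circ)$.

**(E2)** The estimate $\widetilde\nabla_i$ has variance at most $\frac{w_i}B\sum_jA_{ji}\omega_j(\hat q_j-q_j^\circ)^2$, and $|\widetilde\nabla_i|\le w_i(\|q^\circ\|_\infty+\|\hat q-q^\circ\|_\infty)$.

Exact products have batch size $\infty$. We denote the errors of the row estimates by

$$\xi_j=\sigma_j(s_j-(Ax)_j),\qquad\xi_j^+=\sigma_j(s_j^+-(Ax^+)_j),$$

with $\xi_j^+=0$ when row $j$ is asleep. The refreshes divide the iterations into *phases*, and a phase ends with the iteration that performs a refresh.

**Definition 3.3.** An iteration is *accurate* if the following hold.

**(A1)** Each estimate of a value $(Av)_j$ in Lines 1 and 4 has error at most $\max\{1,(Av)_j/(5L)\}$.

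**(A2)** For every row $j$, and every interval of iterations that ends with this one and lies within one phase, the sum of $\xi_j^+$ over the interval has absolute value at most $1$.

A run is accurate if all of its iterations are accurate.

By (A2), $|r_j|\le1/L$ as long as the iterations are accurate.

**Theorem 3.4.** *Suppose that the original instance is feasible and that the estimates have batch size $B$ with $p\ge2/B$. The probability that the run is accurate and returns "infeasible" is at most $1/(5U)$.*

*Proof of Theorem 1.1.* Use exact products and $p=0$. The run is deterministic and accurate, so by Theorem 3.4 it never rejects a feasible instance. Any returned vector is a solution by Proposition 2.1(c). An iteration consists of four products with $A$ or $A^T$, together with entrywise operations. It takes $O(N)$ work and logarithmic depth. □

The rest of this section proves Theorem 3.4.

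## 3.2 Step 1: Stability Guarantee

We first show that no row with a large value takes part in a step. This is the source of width-independence.

**Lemma 3.5** (stability)**.** *Suppose that all iterations before $t$ were accurate, and that Line 1 of iteration $t$ satisfies (A1). Then in iteration $t$:*

*(a) $|\ln(x_i^+/x_i)|\le6/K$, and hence $|x_i^+-x_i|\le0.03x_i$, for every $i$.*

*(b) Every awake row has $(Ax)_j\le5L$ and $(Ax^+)_j\le5L$.*

*(c) Every covering row with $s_j>4L$ has $(Ax^+)_j\ge\frac34s_j\ge3L$.*

*Proof.* We maintain the following invariant by induction on $t$. At the start of an iteration, a packing row that has been doubled $d$ times satisfies

$$\max\{(Ax)_j,(Ax^\circ)_j\}\le3L\exp(6d/K). \tag{3.1}$$

It holds initially because $A\mathbb 1\le\mathbb 1$. Since $d\le R$, the right side is at most $3L\exp(1/4)<4L$.

Assume (3.1). For a packing row, (A1) gives $s_j\le4L+1$, so $\hat q_j\le5$. For an awake covering row, $s_j\le4L$ and (A1) force $(Ax)_j\le4L+1$. Its estimate then has error at most $1$, so $\hat q_j\le1+2/L$. Hence (E2) gives $|\widetilde\nabla_i|\le6w_i$, which proves (a).

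Part (b) follows from $1.03(4L+1)\le5L$. If $s_j>4L$, then (A1) gives $(Ax)_j\ge0.9s_j$, and (c) follows from (a).

It remains to restore (3.1) when iteration $t$ is accurate. Refreshes and restarts do not increase its left side. So nothing needs to be shown if $(Ax^+)_j<3L$. Otherwise $q_j\ge3-2/L$ after Line 4, and $q_j\ge\frac12(3-3/L)\ge1$ after Line 5. The row is therefore doubled, while by (a) the left side of (3.1) has grown by a factor of at most $\exp(6/K)$. □

## 3.3 Step 2: Queue Guarantees

The next lemma says that few doublings imply small violation.

**Lemma 3.6** (violation)**.** *If an accurate run does not stop in Line 6, then $g(\bar x)\le\varepsilon\mathbb 1$.*

*Proof.* A retired row has $\sum_t(Ax^{(t)})_j\ge\frac34\cdot2T\ge T$ by Lemma 3.5(c), so $\bar x$ satisfies it.

For any other row, we track $Q=L(q_j+q_j^\circ+r_j)$, which starts at $0$. It changes as follows.

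- When the row is awake, Line 4 increases $Q$ by at least $g_j(x^+)$ if the row is clean, and by at least $g_j(x^+)+\xi_j^+$ otherwise.
- A refresh does not decrease $Q$.
- Between iterations $Q\le2L+1$. So a reset in Line 1 decreases $Q$ by at most $2L+1$.
- After Line 4 we have $q_j\le6$, by Lemma 3.5(b) and (A1). So a reset in Line 6 decreases $Q$ by at most $7L+1$.

Within one phase, the iterations in which the row is not clean in Line 4 form an interval. By (A2), their errors $\xi_j^+$ sum to at least $-1$. We charge this loss to the reset that made the row unclean.

Suppose that the row sleeps $S$ times. It doubles at most $R-1$ times, so

$$\sum_{t:\ j\text{ awake}}g_j(x^{(t)})\le(2L+1)+(R-1)(7L+2)+S(2L+2).$$

In each of the $S$ other iterations, $g_j(x^{(t)})\le1-3L\le-(2L+2)$ by Lemma 3.5(c). Therefore $\sum_tg_j(x^{(t)})\le8LR\le\varepsilon T$. □

An *epoch* of a row is a maximal interval of iterations that begin with the same value of its weight. The epoch is *complete* if it ends with a doubling. A covering queue can only rise slowly, so its multiplier must be large for many iterations before it doubles.

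**Lemma 3.7** (slow rise)**.** *If the iterations up to the end of a complete epoch of a covering row $j$ are accurate, then the values $\hat q_j$ in that epoch sum to at least $L/18$.*

*Proof.* Let $M$ and $M'$ be the values of $\max\{q_j,q_j^\circ\}$ before Line 1 and after Line 5 of an iteration. The epoch begins with $M=0$ and ends with $M'\ge1$.

If the row is asleep, then $M'=0$. If it is awake, let $q_j^+$ be its queue after Line 4. Since $s_j^+\ge-1$, we have $q_j^+\le q_j+2/L$. Together with $|r_j|\le1/L$, this gives $M'\le M+3/L$. Hence at least $L/6$ iterations of the epoch have $M'>\max\{M,1/2\}$.

Consider one of these iterations. Without a refresh, $q_j^+=M'$. With a refresh, $q_j^+=2M'-q_j^\circ-r_j\ge M'-1/L$. Lemma 3.5 and (A1) give

$$|\hat q_j-q_j^+|\le|s_j-s_j^+|/L\le0.15+2/L.$$

So $\hat q_j\ge0.35-3/L\ge1/3$. □

## 3.4 Step 3: Mirror Descent Guarantee

Fix the vector $u$ from Proposition 2.1(b), and let $W_j=\max\{1,(Au)_j\}$. Then

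$$1\le W_j\le U,\qquad g_j(u)\le-(W_j-1).$$

Write $H(x,x')=\sum_iw_ih(x_i,x_i')$. We define a potential $\Phi$ and a distance $G$ to the snapshot:

$$\Phi=K\sum_iw_i\big(D(u_i,x_i)+D(u_i,x_i^\circ)\big)+\frac L2\sum_j\omega_j\big(q_j^2+(q_j^\circ+r_j)^2+r_j^2\big),$$

$$G=K\,H(x,x^\circ)+\frac L6\sum_j\omega_j(q_j-q_j^\circ)^2.$$

Both are nonnegative. The next lemma bounds the increase of $\Phi$ in a step by a small multiple of $G$.

**Lemma 3.8** (mirror descent)**.** *Condition on a history in which all iterations before $t$ were accurate. Let $\Phi$ and $G$ be the values at the start of iteration $t$, and let $\Phi'$ be the potential after Line 4. Let $\mathcal E$ be the event that Line 1 satisfies (A1). Then*

$$\mathbf E\Big[\mathbf 1_{\mathcal E}\Big(\Phi'+\sum_jy_j(W_j-1)\Big)\Big]\le\Phi+\frac2BG.$$

*Proof.* First fix an outcome of Line 1 in $\mathcal E$, so that Lemma 3.5 applies. The resets in Line 1 do not increase $\Phi$, and they do not affect awake rows. We abbreviate

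$$H^+=H(x^+,x),\quad H^\circ=H(x,x^\circ),\quad\zeta=\widetilde\nabla-\nabla,\quad\|z\|^2=\sum_{j\text{ awake}}\omega_jz_j^2.$$

We will use $A^T\omega\le w$ several times.

*The primal terms.* Since $(\sqrt{x_i}+\sqrt{x_i^+})^2\le5x_i$,

$$\zeta_i(x_i-x_i^+)\le\frac{Kw_i}4h(x_i^+,x_i)+\frac{5x_i\zeta_i^2}{Kw_i}.$$

Also $\langle\nabla,u-x^+\rangle=\sum_jy_j(g_j(u)-g_j(x^+))$. By Lemma 2.3, the terms $Kw_iD(u_i,x_i)$ increase in total by at most

$$\sum_jy_j\big(g_j(u)-g_j(x^+)\big)+\langle\zeta,u-x\rangle-\frac{3K}4H^++\frac5K\sum_i\frac{x_i\zeta_i^2}{w_i}. \tag{3.2}$$

*The queue terms.* For an awake row, Cauchy-Schwarz, Fact 2.2(c) and Lemma 3.5(b) give

$$(A(x^+-x))_j^2\le2\,(A(x+x^+))_j\sum_iA_{ji}h(x_i^+,x_i)\le20L\sum_iA_{ji}h(x_i^+,x_i).$$

Hence $\|A(x^+-x)\|^2\le20LH^+$. Apply Lemma 2.4 with $a=(g_j(x)+\xi_j)/L$ and $b=(g_j(x^+)+\xi_j^+)/L$. We have

$$L^2(b-a)^2\le3(A(x^+-x))_j^2+3\xi_j^2+3(\xi_j^+)^2.$$

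So the terms $\frac L2\omega_jq_j^2$ increase in total by at most

$$\sum_jy_j\big(g_j(x^+)+\xi_j^+\big)+30H^++\frac3{2L}\big(\|\xi\|^2+\|\xi^+\|^2\big)-\frac L2\|\hat q-q\|^2. \tag{3.3}$$

*The residual terms.* For a clean awake row, $r_j$ changes by $-\xi_j^+/L$, which has mean zero. So the terms $\frac L2\omega_j((q_j^\circ+r_j)^2+r_j^2)$ increase in expectation by at most $\frac1L\mathbf E\|\xi^+\|^2$.

*The variances.* By (E1) and Fact 2.2(c),

$$\mathbf E\big[\|\xi^+\|^2\mid x^+\big]\le\frac2BH(x^+,x^\circ)\le\frac4B(H^++H^\circ).$$

Rows that are asleep have $\hat q_j=q_j^\circ=0$. So (E2) and Lemma 3.5(b) give

$$\mathbf E\sum_i\frac{x_i\zeta_i^2}{w_i}\le\frac1B\sum_j(Ax)_j\,\omega_j(\hat q_j-q_j^\circ)^2\le\frac{10L}B\big(\|\hat q-q\|^2+\|q-q^\circ\|^2\big).$$

Now add (3.2), (3.3) and the residual terms, and take expectations. The terms $y_jg_j(x^+)$ cancel, while $\langle\zeta,u-x\rangle$ and $y_j\xi_j^+$ have mean zero. The coefficients of $\mathbf EH^+$ and $\|\hat q-q\|^2$ are

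$$-\frac{3K}4+30+\frac{10}{LB}\le0\qquad\text{and}\qquad-\frac L2+\frac{50L}{KB}\le0.$$

Using $g_j(u)\le-(W_j-1)$, we obtain

$$\mathbf E\Big[\Phi'+\sum_jy_j(W_j-1)\ \Big|\ \text{Line 1}\Big]\le\Phi+\frac3{2L}\|\xi\|^2+\frac{10}{LB}H^\circ+\frac{50L}{KB}\|q-q^\circ\|^2.$$

Finally we average over Line 1. Let $\mathcal J$ be the set of rows that are not retired and have $(Ax)_j\le5L$ at the start of the iteration. This set is fixed before Line 1, and on $\mathcal E$ it contains all awake rows.

Enlarge both norms on the right to sums over $\mathcal J$, using the queue values from the start of the iteration. The right side is then nonnegative for every outcome of Line 1, so we may drop the indicator $\mathbf 1_{\mathcal E}$ from it. By (E1), $\mathbf E\sum_{j\in\mathcal J}\omega_j\xi_j^2\le\frac2BH^\circ$. The resulting bound is

$$\Phi+\frac{13}{LB}H^\circ+\frac{50L}{KB}\sum_j\omega_j(q_j-q_j^\circ)^2\le\Phi+\frac2BG.\qquad\square$$

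**Lemma 3.9** (refresh)**.** *From any state, a refresh decreases $\Phi$ by at least $G$ and sets $G$ to zero.*

*Proof.* By Fact 2.2(b), the primal terms decrease by exactly $KH(x,x^\circ)$. For a row, put $\delta=q_j-q_j^\circ$. Then

$$q_j^2+(q_j^\circ+r_j)^2+r_j^2-\tfrac12(q_j+q_j^\circ+r_j)_+^2\ge\tfrac12(\delta-r_j)^2+r_j^2\ge\tfrac13\delta^2.$$

Multiply by $L\omega_j/2$ and sum over the rows. □

## 3.5 Step 4: Putting All Together

We account for Line 6 with a balance $\Gamma$. It starts at $\frac L{18}\sum_jW_j$ and changes in three ways.

- Each iteration deposits $\sum_jy_j(W_j-1)$ after Line 4.
- Doubling a row from weight $\omega_j$ deposits $\frac L2\omega_j$.
- Initializing or restarting a column withdraws $2Kw_iD(u_i,1)$, where $w_i$ is its new weight.

**Lemma 3.10.** *After any number of accurate iterations, $\Gamma\ge\frac L{36}\sum_j\omega_jW_j$.*

*Proof.* A complete epoch of row $j$ at weight $\omega$ deposits at least

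$$\frac L2\omega+\frac L{18}\omega(W_j-1)\ge\frac L{18}\omega W_j.$$

For covering rows this uses Lemma 3.7, and for packing rows $W_j=1$. The weights of the complete epochs sum to $\omega_j-1$. So the initial balance and the deposits together are at least $\frac L{18}\sum_j\omega_jW_j$.

The successive weights of column $i$ are distinct powers of two, and they sum to at most $2w_i\le4(A^T\omega)_i$. By Fact 2.2(a), $D(u_i,1)\le\ell u_i$. The withdrawals therefore total at most

$$8K\ell\sum_iu_i(A^T\omega)_i=8K\ell\sum_j\omega_j(Au)_j\le\frac L{36}\sum_j\omega_jW_j.\qquad\square$$

*Proof of Theorem 3.4.* Let $Z_t$ be the value of $\Phi+pG+\Gamma$ after iteration $t$ if the first $t$ iterations were accurate, and let $Z_t=0$ otherwise. If the algorithm stops, keep $Z_t$ constant afterwards. By Lemma 3.10, $Z_t\ge0$. The initial withdrawals equal the initial potential, and initially $G=0$, so

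$$Z_0=\frac L{18}\sum_jW_j\le\frac L{18}mU.$$

We claim that $Z_t$ is a supermartingale. Condition on an accurate history before iteration $t$ in which the algorithm has not stopped. Let $\Gamma\ge0$ be the balance at that point. Use one prime for values after Line 4 and two primes for values after Line 5.

Line 6 does not increase the sum of $\Phi$, $pG$ and the balance. Indeed, a doubled row removes at least $\frac L2\omega_j$ from $\Phi$, which covers its deposit. A restarted column replaces a nonnegative term of $\Phi$ by the amount that it withdraws. Both operations set the affected terms of $G$ to zero. Consequently

$$Z_t\le\mathbf 1_{\mathcal E}\Big(\Phi''+pG''+\Gamma+\sum_jy_j(W_j-1)\Big).$$

This also holds when iteration $t$ is inaccurate, because the right side is nonnegative.

By Lemma 3.9, the expectation of $\Phi''+pG''$ over the coin in Line 5 is at most

$$p(\Phi'-G')+(1-p)(\Phi'+pG')\le\Phi'.$$

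Lemma 3.8 and $2/B\le p$ now give $\mathbf EZ_t\le\Phi+pG+\Gamma=Z_{t-1}$, as claimed.

By Lemma 3.6, an accurate run can return "infeasible" only in Line 6. In that case some $\omega_j=2^R\ge U^3$, so $Z_T\ge\frac L{36}U^3$ by Lemma 3.10. By Markov's inequality and $U\ge10m$, this has probability at most $2m/U^2\le1/(5U)$. □

# 4 Our Solver with Sampled Products

We now choose

$$p=\sqrt{\frac{n+m}{2N}}\le1,\quad\Lambda=\ln(100mT^2U),\quad\tau=\lceil\Lambda/p\rceil,\quad B=\lceil100L\tau\Lambda\rceil.$$

Thus $2/p\le B=\widetilde O(1/p)$. Each of the three rounds of estimates in an iteration uses fresh randomness.

**Row Estimates.** To estimate $Av$, draw independent uniform thresholds $\theta_1,\dots,\theta_n\in[0,1)$. Call row $j$ *anchored* if $(Ax^\circ)_j\le20L$. Let $a=x^\circ$ for an anchored row and $a=0$ for any other row. The estimate for row $j$ is

$$(Aa)_j+\sum_{i:\ \theta_i<\pi_{ji}}\frac{A_{ji}(v_i-a_i)}{\pi_{ji}},\qquad\text{where }\pi_{ji}=\min\{1,\ BA_{ji}(v_i+a_i)\}.$$

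**Column Estimates.** For column $i$, draw rows $J_1,\dots,J_B$ independently, each equal to $j$ with probability $A_{ji}\omega_j/(A^T\omega)_i$. Set

$$\widetilde\nabla_i=\sum_jA_{ji}\sigma_j\omega_jq_j^\circ+\frac{(A^T\omega)_i}B\sum_{b=1}^B\sigma_{J_b}\big(\hat q_{J_b}-q_{J_b}^\circ\big).$$

## 4.1 Step 1: Variance Guarantee

**Lemma 4.1.** *These estimates have batch size $B$. Moreover, for $|\lambda|\le B$, the error $X$ in the estimate of $(Av)_j$ satisfies*

$$\mathbf E\exp(\lambda X)\le\exp\big(\lambda^2((Av)_j+20L)/B\big). \tag{4.1}$$

*Proof.* Both estimates are unbiased by construction. Property (E2) follows by bounding the variance of each sample by its second moment and using $(A^T\omega)_i\le w_i$.

The error $X$ is a sum of independent centered terms, one for each entry with $0<\pi_{ji}<1$. Each term has absolute value at most $1/B$, and

$$\operatorname{Var}X\le\frac1B\sum_iA_{ji}\frac{(v_i-a_i)^2}{v_i+a_i}\le\frac{(Av)_j+20L}B. \tag{4.2}$$

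Inequality (4.1) follows from $\exp(z)\le1+z+z^2$ for $|z|\le1$.

For an anchored row, (E1) follows from the first bound in (4.2) and Fact 2.2(c). For any other row, that bound equals $(Av)_j/B$. If $(Av)_j\le5L$, the triangle inequality gives

$$\sum_iA_{ji}h(v_i,x_i^\circ)\ge\Big(\sqrt{(Ax^\circ)_j}-\sqrt{(Av)_j}\Big)^2\ge5L\ge(Av)_j.$$

So (E1) holds for this row as well. □

## 4.2 Step 2: Accuracy Guarantee

**Lemma 4.2.** *The run is accurate with probability at least $1-1/(10U)$.*

*Proof.* For (A1), put $\beta=\max\{1,(Av)_j/(5L)\}$, so that $(Av)_j+20L\le25L\beta$. Using (4.1) with $\lambda=\pm B/(50L)$,

$$\Pr[|X|>\beta]\le2\exp(-B\beta/(100L))\le2\exp(-\Lambda).$$

There are at most $2mT$ such estimates.

For (A2), fix a row $j$ and an interval of at most $\tau$ iterations. Let $X_t=\xi_j^+$ if all iterations before $t$ were accurate, Line 1 of iteration $t$ satisfied (A1), and the row is awake. Otherwise, and after the algorithm stops, let $X_t=0$. By Lemma 3.5(b) and (4.1), the conditional expectation of $\exp(\lambda X_t)$ given the past is at most $\exp(25L\lambda^2/B)$. Taking $\lambda=\pm B/(50L\tau)$ and summing over the interval,

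$$\Pr\Big[\Big|\sum_tX_t\Big|>1\Big]\le2\exp(-B/(100L\tau))\le2\exp(-\Lambda).$$

There are at most $mT^2$ choices of row and interval.

Finally, some phase is longer than $\tau$ with probability at most $T(1-p)^\tau\le T\exp(-\Lambda)$.

If there is an inaccurate iteration, the first one triggers one of the events above. Their total probability is at most $7mT^2\exp(-\Lambda)<1/(10U)$. □

## 4.3 Step 3: Putting All Together

**Lemma 4.3.** *The sampled solver can be implemented with expected work $\widetilde O\big(N+T(pN+B(n+m))\big)$ and depth $\widetilde O(T)$.*

The proof is in Appendix A.

*Proof of Theorem 1.2.* A returned vector has passed the final check, so it yields a solution by Proposition 2.1(c). By Theorem 3.4 and Lemmas 4.1 and 4.2, a feasible instance is rejected with probability at most

$$\frac1{5U}+\frac1{10U}\le\frac{\varepsilon}{nm}.$$

We have $T=\widetilde O(1/\varepsilon)$, and both $pN$ and $B(n+m)$ are $\widetilde O(\sqrt{N(n+m)})$. Lemma 4.3 gives the stated work and depth. □

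# Appendix

## A Proof of Lemma 4.3: Efficient Implementation

**Data Structures.** For each column, we build a static balanced binary tree whose leaves are its nonzero entries in sorted order. Each node stores three quantities for the leaves below it:

- the sum of $A_{ji}\omega_j$;
- the number that lie in non-retired anchored rows;
- the number that lie in non-retired rows that are not anchored.

The sums let us draw each $J_b$ in logarithmic time. Within either class of rows, the condition $\theta_i<\pi_{ji}$ selects the entries of column $i$ above a threshold. The counts let us list these entries in logarithmic time per column and per listed entry.

We also maintain the vectors $Ax^\circ$, $A^T\omega$ and $(\sum_jA_{ji}\sigma_j\omega_jq_j^\circ)_i$, and the sums of $x^{(t)}$ and of $s^+$ over the current phase.

**Maintenance.** At a refresh, every clean row has been awake throughout the phase. One product of $A$ with the sum of the $x^{(t)}$ therefore gives all the residuals $r_j$. We then recompute the stored quantities in $O(N)$ time.

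Each of the following events costs logarithmic time per nonzero entry of the affected row or column.

- A row is doubled, or a column is restarted. This happens at most $R$ times for each.
- A row is retired. This happens at most once for each row.
- A reset changes $q_j^\circ$. Between two refreshes this happens at most once for each row.
- A row becomes anchored. Between two refreshes this happens at most once for each row, because $x^\circ$ only decreases there.

The expected number of refreshes is at most $pT$. So maintenance costs $\widetilde O(N+pTN)$ in expectation.

**Sampling.** The column estimates cost $\widetilde O(Bn)$ per iteration, and entrywise operations cost $\widetilde O(n+m)$.

Let $N_j$ be the number of nonzero entries in row $j$. In a round of row estimates at $v$, the conditional expected number of entries listed for a non-retired row $j$ is at most

$$\min\{N_j,\ B((Av)_j+20L)\}. \tag{A.1}$$

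We sum (A.1) over an accurate run.

- When the row is awake, (A.1) is at most $25LB$ by Lemma 3.5(b).
- When it sleeps without retiring, (A1) and Lemma 3.5(a) give $(Ax)_j,(Ax^+)_j\le2s_j$. These values $s_j$ sum to less than $2T$.
- The iteration in which it retires contributes at most $2N_j$.

The sum over all rows and rounds is therefore $O(mBLT+N)$ on an accurate run. On any run it is at most $2NT$. Since $N\le U$, Lemma 4.2 shows that inaccurate runs add only $O(T)$ to its expectation. By the tower property, the expected number of listed entries is $O(mBLT+N)$. This proves the work bound.

**Depth.** Each line of the algorithm consists of entrywise operations, matrix-vector products, and batches of tree queries or updates. A batch of tree operations can be processed level by level, and listed entries can be grouped by row through sorting. Each iteration therefore has polylogarithmic depth, with polylogarithmic overhead in work. □
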